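# The KPZ equation from long-range exclusion with arbitrary asymmetry and general initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gonçalves and Jara derived the stochastic Burgers equation from weakly asymmetric long-range exclusion in equilibrium. Far from equilibrium, convergence was known only when the antisymmetric rates are a specific function of the symmetric ones. We remove this restriction. For every irreducible jump law with a finite fourth moment, every admissible weak asymmetry with nonzero mean, and every density, the height function converges to the solution of the KPZ equation. The initial data need only converge as measures after exponentiation, with at most exponential growth. This includes flat and step data, and proves a prediction of Dembo and Tsai. We also show that the theorem fails if only finite variance is assumed.

## 1. Introduction

### 1.1 The model

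Let $s:\mathbb Z\to[0,\infty)$ be symmetric, with $s(0)=0$ and with support generating $\mathbb Z$. Let $a_n:\mathbb Z\to\mathbb R$ be antisymmetric. Assume
$$D:=\sum_{z>0}z^2s(z)<\infty,\qquad |a_n|\le Cs,\qquad m_n:=\sum_z z\,a_n(z)\to m\ne0. \tag{1}$$
A particle at $x$ jumps to $x+z$, if that site is empty, at rate $n^2(s(z)+n^{-1/2}a_n(z))$. Throughout, $n$ is large and constants $C$ do not depend on $n$.

Fix $\rho\in(0,1)$. Write $\chi=\rho(1-\rho)$ and $\xi_x=\eta_x-\rho$, where $\eta_x\in\{0,1\}$ is the occupation variable. A *height function* is a function $H:\mathbb Z\to\mathbb R$ with $H(x)-H(x-1)=\xi_x$. For $u<v$, a jump from $u$ to $v$ lowers $H$ by one on $[u,v)$, and a jump from $v$ to $u$ raises it by one there. Put
$$\theta=\frac{m_n}{D\sqrt n},\qquad \alpha=\frac{Da_n}{m_n},\qquad \beta=D\theta(1-2\rho),\qquad c=D\theta^2\chi\Big(1-\frac{\theta^2\chi}{12}\Big).$$
The rates are then $n^2(s+\theta\alpha)$, with $|\alpha|\le Cs$ and $\sum_{z>0}z\alpha(z)=D/2$. Define
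$$Z_t(x)=\exp\big(\theta H_t(x)+cn^2t\big),\qquad \mathcal Z^n_t(X)=Z_t\big(\lfloor nX+\beta n^2t\rfloor\big).$$

The limit will be the mild solution of the stochastic heat equation
$$\partial_t\mathcal Z=D\,\partial_X^2\mathcal Z+\kappa\,\mathcal Z\dot{\mathcal W},\qquad \mathcal Z_0=\zeta,\qquad \kappa^2=2\chi m^2/D, \tag{2}$$
where $\dot{\mathcal W}$ is space-time white noise. For a nonnegative measure $\zeta$ of at most exponential growth, this solution exists and is unique [CD]. If $\zeta\neq0$, it is strictly positive for $t>0$ [M, CK], and $\log\mathcal Z$ is the Cole–Hopf solution of the KPZ equation.

### 1.2 Previous results

Gonçalves and Jara [GJ] take $a_n$ to be a multiple of a fixed function and assume only finite variance. Starting from the invariant Bernoulli measure, they prove that the density field converges to the stationary energy solution of the stochastic Burgers equation, which is unique by [GP]. Their method tolerates initial laws of bounded relative entropy (see [GJS]), but not deterministic ones.

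Far from equilibrium, Bertini and Giacomin [BG] treated nearest-neighbour jumps, and Amir, Corwin and Quastel [ACQ] added step data. To describe the results for longer jumps, put
$$K(k)=\sum_{z>0}s(z)(z-|k|)_+,\qquad q(z)=K(z)+z\Big(\frac{s(z)}2-\alpha(z)\Big)\quad(z\ge1). \tag{3}$$
The *tuning condition* $q\equiv0$ determines $a_n$ from $s$ up to a scalar. It fails already for range two with $a_n(z)=\operatorname{sgn}(z)s(z)$.

* Dembo and Tsai [DT] proved convergence to (2) for range at most $3$, $\rho=1/2$ and $q=O(n^{-1})$. They treat step data and data satisfying Hölder moment bounds. They predicted that neither the range restriction nor the tuning is needed.
* Yang [Y1] allowed any finite range, for $\rho=1/2$, data satisfying Hölder moment bounds, and $q=O(n^{-1/2})$. He outlines an extension to rates with all moments, and leaves the removal of the tuning open.

Related non-equilibrium results concern speed-change perturbations of the nearest-neighbour process that are of lower order than its asymmetry [Y2], and Ginzburg–Landau models whose initial density relative to equilibrium is polynomially bounded [Y3].

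### 1.3 New results

**Theorem 1.** *Assume (1) and $\sum_z z^4s(z)<\infty$. Take deterministic initial heights and put $\zeta_n=\frac1n\sum_xZ_0(x)\delta_{x/n}$. Suppose that $\zeta_n\to\zeta$ vaguely and that, for some $A_0$,*
$$\sup_n\int e^{-A_0|X|}\,\zeta_n(dX)<\infty. \tag{4}$$

*(a) The field $\mathcal Z^n$ converges in law to the solution of (2), uniformly on compact subsets of $(0,\infty)\times\mathbb R$.*

*(b) If in addition $\mathcal Z_0^n$ converges locally uniformly to a continuous function, the convergence is uniform on compact subsets of $[0,\infty)\times\mathbb R$.*

The theorem extends to random initial data that converge in law, provided the integrals in (4) are tight. To see this, pass to a subsequence along which the data and these integrals converge jointly, apply Skorokhod's representation theorem, and condition on the data. In particular it covers Bernoulli data and proves the prediction of [DT].

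**Corollary 2.** *Assume (1) and a finite fourth moment.*

*(a) For data as in Theorem 1 with $\zeta\ne0$, the density field*
$$\mathcal Y^n_t(\psi)=\frac1{\sqrt n}\sum_x\xi_x(t)\,\psi\Big(\frac{x-\beta n^2t}n\Big),\qquad \psi\in C_c^\infty(\mathbb R),$$
*converges in law, locally uniformly in $t>0$, to $\mathcal Y=\frac Dm\partial_X\log\mathcal Z$. This is the Cole–Hopf solution of*
$$\partial_t\mathcal Y=D\partial_X^2\mathcal Y+m\,\partial_X\mathcal Y^2+\sqrt{2D\chi}\,\partial_X\dot{\mathcal W}.$$

*(b) Let $m>0$ and start from $\eta_x=\mathbf 1_{x\le0}$. Let $\mathcal N_t(x)$ be the number of particles strictly to the right of $x$. For every $\rho\in(0,1)$, with $x=\lfloor nX+\beta n^2t\rfloor$, the field*
$$\log(n\theta\chi)-\theta\big(\mathcal N_t(x)+\rho x\big)+cn^2t \tag{5}$$
*converges in law to $\log\mathcal Z_t(X)$ with $\zeta=\delta_0$. In particular, its one-point limit is the crossover law of [ACQ].*

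*Proof.* Summation by parts gives $\mathcal Y_t^n(\psi)=-\frac D{m_n}\int\psi'\log\mathcal Z_t^n$, so (a) follows from Theorem 1 and positivity. For (b), take $H_t(x)=\theta^{-1}\log(n\theta\chi)-\mathcal N_t(x)-\rho x$. Summing two geometric series gives (4) and $\zeta_n\to\delta_0$. ∎

Some assumption beyond finite variance is necessary.

**Proposition 3.** *There are rates satisfying (1), with $a_n$ independent of $n$, for which (5) is not tight at $\rho=\frac12$, $t=1$, $X=0$.*

We do not claim that the exponent $4$ is optimal. For rates with finite variance and infinite fourth moment, Theorem 1 does not contain the equilibrium result of [GJ]. We leave open whether finite variance suffices for continuous initial profiles.

### 1.4 Method

There are two main ingredients. The first is a *linear corrector*. Untuned rates produce a drift of size $n$ in the equation for $Z$. We cancel it by multiplying $Z$ by $1+\theta\ell$, where $\ell$ is linear in $\eta$ and comes from a one-dimensional Poisson equation.

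The second is a *self-normalised Feynman–Kac estimate*. The remaining large drift has size $\sqrt n$. We show that it obeys the same moment bound as the noise, with an extra factor $n^{-1/8}$. The moment estimates then close by Gronwall's lemma.

The exponential transform is due to Gärtner [G], and the overall scheme to [BG]. Gradient and weakly vanishing errors appear in [DT]. Our balanced functions correspond to the pseudo-gradients of [Y1], where a spatial truncation is also used. Correctors and Feynman–Kac bounds are classical in hydrodynamic limits [KL]. The measure $\pi$ below is a product shock measure of the kind studied in [BS].

Sections 2–5 prove Theorem 1 and assume its hypotheses. Section 6 proves Proposition 3.

## 2. The corrected Cole–Hopf transform

For $u<v$, exchanging $\eta_u$ and $\eta_v$ replaces $H$ by $H^{uv}=H+(\eta_v-\eta_u)\mathbf 1_{[u,v)}$. Write $f^{uv}(H)=f(H^{uv})$ and $e_{uv}=(\eta_u-\eta_v)^2$. The generator is $n^2L$, where
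$$Lf=\sum_{u<v}c_{uv}(f^{uv}-f),\qquad c_{uv}=s(v-u)+\theta\alpha(v-u)(\eta_u-\eta_v).$$
Let $\tau$ be the unit shift. It acts on functions of $\eta$ by $\tau\xi_x=\xi_{x+1}$, and on sequences by $\tau\varphi(x)=\varphi(x+1)$. Put
$$\nabla=\tau-1,\qquad\nabla^-=1-\tau^{-1},\qquad\Delta=\nabla\nabla^-,$$
$$\mathcal A=d_+\nabla-d_-\nabla^-,\qquad d_\pm=D\mp\beta/2.$$

For finite $\Lambda\subset\mathbb Z$ let $\xi_\Lambda=\prod_{x\in\Lambda}\xi_x$. For $f=\sum_\Lambda f_\Lambda\xi_\Lambda$ set
$$|f|_0=\sum_\Lambda|f_\Lambda|,\qquad |f|_1=\sum_\Lambda|f_\Lambda|\big(1+\max_{x\in\Lambda}|x|\big),$$
with $\max\emptyset=0$. Since $\xi_x^2=\chi+(1-2\rho)\xi_x$ and $\chi+|1-2\rho|\le1$, the space $\mathcal B=\{|f|_1<\infty\}$ is a Banach algebra. We write $Zf$ for the sequence $x\mapsto Z(x)\tau^xf$.

**Proposition 4.** *There are functions $\ell=\sum_k\ell_k\xi_k$, $F$, $G$, $W$, bounded in $\mathcal B$ uniformly in $n$, and functions $g_j$ with $\sum_{j\in\mathbb Z}\|g_j\|_\infty\le C$, such that:*

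1. *$G_\emptyset=0$ and $W_\emptyset=O(\theta)$;*
2. *$e^{\theta H(0)}g_j$ changes sign under $H\mapsto H^{j,j+1}$;*
3. *the sequence $Y=Z(1+\theta\ell)$ satisfies*
$$(L+c)Y=\mathcal AY+\theta\Delta(ZF)+\theta^2\nabla(ZG)+\theta^3\sum_jZg_j+\theta^4ZW. \tag{6}$$

We first construct $\ell$. The kernel $K$ in (3) satisfies $\sum K=D$ and $\sum k^2K(k)<\infty$. With $\mathcal K=\sum_kK(k)\tau^k$, we have $\Delta\mathcal K=\sum_zs(z)(\tau^z-1)$.

**Lemma 5.** *There is an even function $w$ on $\mathbb Z$, with $w(0)=0$, such that*
$$(K*\Delta w)(z)+s(z)w(z)=q(z)/2\qquad(z\ge1). \tag{7}$$
*With $\ell_k=w(k)-w(k-1)$, it satisfies $\sum_k(1+k^2)|\Delta w(k)|+\sum_k(1+|k|)|\ell_k|\le C$.*

*Proof.* For even $w$ with $w(0)=0$, equation (7) reads
$$\sum_{k\ge1}\big(s(k-z)+s(k+z)\big)\big(w(k)-w(z)\big)=q(z)/2 .$$
Consider the Hilbert space of functions on $\{1,2,\dots\}$ with $f(1)=0$ and norm given by $\|f\|^2=\sum_{j\ge1}(\nabla f(j))^2$. Define
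$$\mathcal E(f,f)=\sum_{1\le j<k}\big(s(k-j)+s(k+j)\big)(f(k)-f(j))^2 .$$
Cauchy–Schwarz gives $\mathcal E(f,f)\le2D\|f\|^2$. For the converse, write $1$ as a sum of elements of the support of $s$, with the positive ones first. This gives a path of fixed shape from $j$ to $j+1$ inside $[j,\infty)$, so $\|f\|^2\le C\mathcal E(f,f)$.

We have $|f(z)|\le\sqrt z\,\|f\|$, $\sum z^2|q(z)|\le C$, and
$$\sum_{z\ge1}q(z)=\frac{D-K(0)}2+\frac{K(0)}2-\frac D2=0.$$
The Riesz theorem gives $w$ with $\|w\|\le C$ and $\mathcal E(w,f)=-\frac12\sum qf$ for all $f$ in the space. Both sides vanish on constants, so we may take $f=\mathbf 1_{\{z\}}$ for any $z\ge1$. This is (7).

Extend $w$ evenly, with $w(0)=0$. By (7) and $|w(z)|\le C\sqrt{|z|}$, the sequence $K*\Delta w$ is bounded in the convolution algebra $\{b:\sum(1+|k|)^2|b(k)|<\infty\}$. By the weighted Wiener lemma, an element of this algebra is invertible if its Fourier transform has no zero. Irreducibility gives
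$$\widehat K(\vartheta)=\sum_{z>0}s(z)\frac{1-\cos z\vartheta}{1-\cos\vartheta}>0,\qquad\widehat K(0)=D.$$
Convolving with $K^{-1}$ proves the bound on $\Delta w$. Since $\|w\|<\infty$, we have $\ell_k\to0$, and hence $\ell_k=-\sum_{j\ge k}\Delta w(j)$. Together with $\ell_{1-k}=-\ell_k$, this proves the bound on $\ell$. ∎

*Proof of Proposition 4.* We fix $\alpha$ and treat $\theta$ as a free small parameter. All bounds are uniform over $|\alpha|\le Cs$.

**Step 1: expansion.** Let $\delta_{uv}=(\eta_v-\eta_u)\mathbf 1_{u\le0<v}$. Then $(L+c-\mathcal A)(Zf)=Z\mathcal T_\theta f$, where
$$\mathcal T_\theta f=\sum_{u<v}c_{uv}\big(e^{\theta\delta_{uv}}f^{uv}-f\big)+cf-d_+\big(e^{\theta\xi_1}\tau f-f\big)-d_-\big(e^{-\theta\xi_0}\tau^{-1}f-f\big).$$
Similarly $\nabla(Zf)=Z\nabla_\theta f$ and $\Delta(Zf)=Z\Delta_\theta f$, where
$$\nabla_\theta f=e^{\theta\xi_1}\tau f-f,\qquad\Delta_\theta f=e^{\theta\xi_1}\tau f+e^{-\theta\xi_0}\tau^{-1}f-2f.$$

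For affine $f\in\mathcal B$, the function $\mathcal T_\theta f$ is a finite combination of fixed elements of $\mathcal B$, with coefficients analytic in $\theta$. These elements have degree at most $3$ and norm at most $C|f|_1$. Indeed,
$$e^{\theta\delta_{uv}}f^{uv}-f=\big(\delta_{uv}\sinh\theta+\delta_{uv}^2(\cosh\theta-1)\big)f^{uv}+(f_{\{u\}}-f_{\{v\}})(\eta_v-\eta_u),$$
and both resulting series converge in $\mathcal B$ because $D<\infty$. We may therefore expand $\mathcal T_\theta=T_0+\theta T_1+\theta^2T_2+\cdots$, with remainders bounded in $\mathcal B$.

We have $T_01=0$ and $T_0\ell=\Delta(\mathcal K-D)\ell$. Writing $s$ and $\alpha$ for their values at $v-u$, we also have
$$\begin{aligned}T_1f={}&\sum_{u<v}\alpha\,(\eta_u-\eta_v)(f^{uv}-f)+\sum_{u\le0<v}s\,(\eta_v-\eta_u)f^{uv}\\&-D(\xi_1\tau f-\xi_0\tau^{-1}f)-D(\rho-\tfrac12)(\tau f-\tau^{-1}f),\\T_21={}&\sum_{u\le0<v}(s/2-\alpha)\,e_{uv}.\end{aligned}$$
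In the last line, the contributions of $c$ and $d_\pm$ cancel because $\xi_x^2=\chi+(1-2\rho)\xi_x$.

In particular $T_11=(\mathcal K-D)(\xi_1-\xi_0)$. Define
$$F_0=\sum_{j\ge1}\Big(\sum_{k\ge j}K(k)\Big)(\xi_j-\xi_{1-j}),\qquad F=F_0+(\mathcal K-D)\ell .$$
Then $|F|_1\le C$ and $\nabla^-F_0=(\mathcal K-D)\xi_0$, so $T_11+T_0\ell=\Delta F$. Consequently, for some $R_0$ bounded in $\mathcal B$,
$$\mathcal T_\theta(1+\theta\ell)-\theta\Delta_\theta F=\theta^2Q+\theta^3R_0+O(\theta^4), \tag{8}$$
where $Q=T_21+T_1\ell-(\xi_1\tau F-\xi_0\tau^{-1}F)$.

**Step 2: $Q$ is a gradient.** Write $f\equiv f'$ if $f-f'=\nabla h$ with $|h|_1\le C$. Telescoping gives $\tau^kf-f=\nabla h$ with $|h|_1\le|k||f|_1+k^2|f|_0$. All the shifts below have summable cost, since $\sum|z|^3s(z)$, $\sum k^2K(k)$ and $\sum k^2|\Delta w(k)|$ are bounded.

First,
$$T_21\equiv\sum_{z>0}z\big(s(z)/2-\alpha(z)\big)e_{0z}.$$
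The first sum in $T_1\ell$ equals
$$\sum_{z>0}\alpha(z)(\tau^{-z}-1)\sum_u\ell_ue_{u,u+z}\equiv0.$$
The second sum equals
$$\ell\cdot\mathcal K(\xi_1-\xi_0)+\sum_{u\le0<v}s\,(\ell_u-\ell_v)e_{uv}\equiv-\xi_0\,\mathcal K\nabla^-\ell-2\sum_{z>0}s(z)w(z)e_{0z}.$$
For the remaining terms, use $\xi_1\tau f-\xi_0\tau^{-1}f\equiv\xi_0\nabla^-f$ and $\tau f\equiv\tau^{-1}f$. Since $\nabla^-\ell=-\sum_k\Delta w(k)\xi_k$, adding up gives
$$Q\equiv\sum_{z>0}\big[z(s(z)/2-\alpha(z))-2s(z)w(z)\big]e_{0z}-\xi_0\sum_kb(k)\xi_k,$$
where $b=K-D\mathbf 1_{\{0\}}-2K*\Delta w$. The sequence $b$ is even and has sum zero. Hence
$$-\xi_0\sum_kb(k)\xi_k=\sum_{k\ne0}b(k)\,\xi_0(\xi_0-\xi_k)\equiv\sum_{z>0}b(z)e_{0z}.$$
By (7), the total coefficient of each $e_{0z}$ vanishes. Thus $Q=\nabla G_1$, where $G_1$ has degree at most $2$ and $|G_1|_1\le C$.

**Step 3: the third-order term.** Let $\mathcal R$ be the reflection $\xi_x\mapsto\xi_{1-x}$. From the definitions,
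$$\mathcal R\mathcal T_\theta=\mathcal T_{-\theta}\mathcal R,\qquad\mathcal R\Delta_\theta=\Delta_{-\theta}\mathcal R,\qquad\mathcal R\ell=-\ell,\qquad\mathcal RF=-F.$$
So (8) gives $\mathcal RQ=Q$ and $\mathcal RR_0=-R_0$. It follows that $G=\frac12(G_1-\tau^{-1}\mathcal RG_1)$ also satisfies $\nabla G=Q$. Both $G$ and $\xi_0G$ are odd under the reflection $\xi_x\mapsto\xi_{-x}$.

Call $f$ *balanced* if $\sum_{|\Lambda|=d}f_\Lambda=0$ for every $d\ge0$. A function that is odd under a reflection is balanced, and shifts preserve this property. Hence $G_\emptyset=0$, and $R=R_0-\tau(\xi_0G)$ is balanced of degree at most $3$. Equation (8) becomes
$$\mathcal T_\theta(1+\theta\ell)=\theta\Delta_\theta F+\theta^2\nabla_\theta G+\theta^3R+O(\theta^4).$$

Since $R$ is balanced, $R=\sum_\Lambda R_\Lambda(\xi_\Lambda-\xi_{\{1,\dots,|\Lambda|\}})$. Move each $\Lambda$ to $\{1,\dots,|\Lambda|\}$ by nearest-neighbour steps, with each point moving monotonically. This takes at most $C(1+\max_{x\in\Lambda}|x|)$ steps and uses any given bond at most three times. A step across $(j,j+1)$ contributes a difference of monomials that is odd under the exchange of $j$ and $j+1$. Therefore
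$$R=\sum_jh_j,\qquad h_j^{j,j+1}=-h_j,\qquad\sum_j|h_j|_0\le C,\qquad|h_0|_1\le C.$$
Set $g_j=h_j$ for $j\ne0$, and $g_0=e^{\theta(\xi_1-\xi_0)/2}h_0$. For $j\neq 0$, the exchange of $j$ and $j+1$ fixes $H(0)$. For $j=0$, it fixes $H(0)+\frac12(\xi_1-\xi_0)=\frac12(H(-1)+H(1))$. This proves property 2. As $|g_0-h_0|_1\le C|\theta|$, the identity
$$\mathcal T_\theta(1+\theta\ell)=\theta\Delta_\theta F+\theta^2\nabla_\theta G+\theta^3\sum_jg_j+\theta^4W \tag{9}$$
defines a function $W$ with $|W|_1\le C$. This proves (6).

**Step 4: the constant term of $W$.** Let $\pi$ be the product measure with density $\rho_+$ on $\{x\ge1\}$ and $\rho_-$ on $\{x\le0\}$, where
$$\rho_+=\frac{e^{\theta\rho}-1}{e^\theta-1},\qquad\rho_-=e^{\theta(1-\rho)}\rho_+ .$$
The Radon–Nikodym derivative of Bernoulli($\rho_-$) with respect to Bernoulli($\rho_+$) is exactly $e^{\theta\xi}$. Hence
$$\pi(e^{\theta\xi_1}\tau f)=\pi(e^{-\theta\xi_0}\tau^{-1}f)=\pi(e^{\theta\delta_{uv}}f^{uv})=\pi(f).$$
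In particular, $\pi$ annihilates $\Delta_\theta F$, $\nabla_\theta G$ and every $g_j$. For local $f$, the same identities give
$$\pi(\mathcal T_\theta f)=c\,\pi(f)+2\theta\sum_{z>0}\alpha(z)\sum_u\pi\big((\eta_{u+z}-\eta_u)f\big)=\big[c-D\theta(\rho_--\rho_+)\big]\pi(f),$$
because the sum over $u$ telescopes to $z(\rho_+-\rho_-)\pi(f)$. By continuity, the resulting identity holds for $f=1+\theta\ell$. Now
$$\rho_--\rho_+=\frac{2\sinh(\theta\rho/2)\sinh(\theta(1-\rho)/2)}{\sinh(\theta/2)}=\theta\chi\Big(1-\frac{\theta^2\chi}{12}\Big)+O(\theta^5),$$
so the bracket is $O(\theta^6)$. Applying $\pi$ to (9) gives $\pi(W)=O(\theta^2)$. Since $\rho_\pm=\rho+O(\theta)$, we conclude that $W_\emptyset=O(\theta)$. ∎

## 3. Localisation and the Feynman–Kac estimate

Fix a time horizon $T$. Put $N=\lfloor n^{7/4}\rfloor$ and $[x]_t=(x-\beta n^2t)/n$.

**Lemma 6.** *Keep $H_0(0)$ and the initial occupation variables in $[-N,N]$, and replace the others by independent Bernoulli($\rho$) variables. The original and modified height processes can be coupled to agree on $[0,T]\times[-N/2,N/2]$ with probability tending to one.*

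*Proof.* On each pair of sites at distance $z$, place two clocks shared by both processes. One exchanges the contents, at rate $n^2(s(z)-|\theta\alpha(z)|)$. The other attempts a jump in the favoured direction, at rate $2n^2|\theta\alpha(z)|$.

No discrepancies are created. An exchange transports them. A directed attempt leaves a discrepancy in place, moves it along the pair, or annihilates it.

Follow a discrepancy starting at $y$, with $|y|>N$. Until its annihilation, its displacement due to exchanges is a symmetric random walk. The total length of the directed attempts that touch it is a compound Poisson process with mean $O(n^{3/2})$. Both have centred fourth moments $O(n^4)$ at time $T$. By Doob's inequality, the probability that the discrepancy ever belongs to a ringing pair reaching distance $|y|/2$ from $y$ is at most $Cn^4/y^4$.

The sum of these probabilities is $O(n^4/N^3)=o(1)$. Outside these events, no ring involving a discrepancy changes a height in $[-N/2,N/2]$. ∎

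Since $\beta n^2=O(n^{3/2})=o(N)$, it suffices to prove Theorem 1 for the modified process. **We work with that process from now on.** Write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm.

By (4), $Z_0(\pm N)\le Cne^{A_0N/n}\le Ce^{(A_0+1)N/n}$. Also $\mathbb Ee^{\pm32\theta\xi_y}\le e^{C/n}$ for $|y|>N$. So, for some $A\ge1$,
$$\frac1n\sum_ye^{-A|y|/n}\|Z_0(y)\|_{32}\le C. \tag{10}$$
The number of jumps across a bond up to time $T$ is dominated by a Poisson variable of mean $Cn^2$, independent of the initial data. This gives the crude bound
$$\|Z_t(y)\|_{32}\le e^{Cn^{3/2}}e^{A|[y]_t|}\qquad(t\le T). \tag{11}$$
It also justifies the infinite sums below.

**Lemma 7.** *Let $V_y(r,H)$, $y\in\mathbb Z$, satisfy $V_y(r,H^{y,y+1})=-V_y(r,H)$. For $0\le t_0\le t\le T$ put*
$$I=\int_{t_0}^t\sum_yV_y(r,H_r)\,dr,\qquad\Sigma^2=\int_{t_0}^t\sum_yV_y(r,H_r)^2\,dr,$$
*and assume that $I$ converges absolutely almost surely. Then, for $p\ge1$,*
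$$\|I\|_p\le Cn^{-1/8}\|\Sigma\|_p+Ce^{-N/(4p)}\big(\|I\|_{2p}+\|\Sigma\|_{2p}\big).$$

*Proof.* Encode $H$ by $(\eta,J)$, where $J=H(0)-H_0(0)\in\mathbb Z$. Replace $V_y$ by zero unless $|J|\le n^3$ both before and after the exchange of $y$ and $y+1$. This preserves antisymmetry. By the Poisson bound, it changes $I$ and $\Sigma$ only on an event of probability at most $e^{-N}$. Denote the new quantities by $I'$ and $\Sigma'$.

We may now read $J$ modulo $10n^3$. Then $(\eta,J)$ is an interacting particle system on a compact space, and local functions form a core [L, Chapter I]. Let $\nu$ be the product of the Bernoulli($\rho$) measure and the uniform law of $J$. The initial law has density at most $e^{C_1N}$ with respect to $\nu$.

Every exchange preserves $\nu$, and $\sum_u\nu((\eta_{u+z}-\eta_u)f)=0$ for local $f$. It follows that $\nu$ is invariant and that
$$-\nu(fLf)=\frac12\sum_{u<v}s(v-u)\,\nu\big((f^{uv}-f)^2\big)\ge c_0\sum_y\nu\big((f^{y,y+1}-f)^2\big)$$
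for some $c_0>0$. For the inequality, use irreducibility to write the transposition $(0,1)$ as a product of transpositions $(u,v)$ with $s(v-u)>0$. Then translate and apply Cauchy–Schwarz. The product identity also holds on height functions, because finitely many exchanges do not change $H$ far to the left.

For $\gamma\in\mathbb R$, antisymmetry and Cauchy–Schwarz give
$$\gamma\,\nu(V_yf^2)=\frac\gamma2\,\nu\Big(V_y\big[f^2-(f^{y,y+1})^2\big]\Big)\le c_0n^2\,\nu\big((f^{y,y+1}-f)^2\big)+\frac{\gamma^2}{4c_0n^2}\,\nu(V_y^2f^2).$$
Thus $\mathcal U=\sum_y\big(\gamma V_y-\gamma^2V_y^2/(4c_0n^2)\big)$ satisfies $\nu(f(n^2L+\mathcal U)f)\le0$.

For a bounded potential with this property, the Feynman–Kac evolution is a contraction on $L^2(\nu)$. This follows by differentiating its squared norm, as in [KL, Appendix 1, §7], and does not require reversibility. Apply this with $V_y\mathbf 1\{|y|\le k,\ |V_y|\le k\}$ in place of $V_y$, and let $k\to\infty$. Fatou's lemma and the bound on the initial density give
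$$\mathbb E\exp\Big(\gamma I'-\frac{\gamma^2(\Sigma')^2}{4c_0n^2}\Big)\le e^{C_1N}.$$
Optimising in $\gamma$, we obtain for all $\sigma,b>0$
$$\mathbb P\big(|I'|>b\sigma\sqrt N/n,\ \Sigma'\le\sigma\big)\le2e^{(C_1-c_0b^2)N}.$$
Fix $b$ so that the right side is at most $e^{-N}$.

We may assume $0<\|\Sigma\|_{2p}<\infty$. Take a union bound over $\sigma=e^k\|\Sigma\|_{2p}$, for integers $|k|\le N$. Also $\mathbb P(\Sigma>e^N\|\Sigma\|_{2p})\le e^{-N}$. Hence, outside an event of probability at most $(2N+3)e^{-N}\le e^{-N/2}$,
$$|I|\le Cn^{-1/8}\big(\Sigma+e^{-N}\|\Sigma\|_{2p}\big).$$
On the exceptional event, use Cauchy–Schwarz. ∎

## 4. Moment bounds and tightness

### 4.1 An estimate for the noise and the errors

Let $Y$ be as in Proposition 4, so that $Y=Z(1+O(\theta))$ uniformly. Put
$$\bar Z_t(y)=\|Z_t(y)\|_{16}+e^{A|[y]_t|}.$$
For a deterministic function $\varphi(r,y)$ on $[t_0,t]\times\mathbb Z$, define
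$$\mathcal I_{t_0,t}(\varphi)=\sum_y\int_{t_0}^t\varphi(r,y)\big(dY_r(y)-n^2\mathcal AY_r(y)\,dr\big)$$
and
$$[\![\varphi]\!]=\int_{t_0}^t\sum_y\big(|\varphi|+n|\nabla^-\varphi|+n^{3/2}|\Delta\varphi|\big)\bar Z\,dr+\Big(n\int_{t_0}^t\sum_y\varphi^2\bar Z^2\,dr\Big)^{1/2}+\frac1{\sqrt n}\sup_r\sum_y|\varphi|\bar Z .$$
By (6), $\mathcal I_{t_0,t}(\varphi)$ is the sum of a martingale and four drift terms.

**Lemma 8.** *Each of these five terms has $L^{16}$ norm at most $C[\![\varphi]\!]$. The term containing the $g_j$ has norm at most $Cn^{-1/8}[\![\varphi]\!]$.*

*Proof.* For the terms containing $F$, $G$ and $W$, sum by parts and use Minkowski's inequality with $|\theta|\le Cn^{-1/2}$.

For the term containing the $g_j$, apply Lemma 7 with $p=16$ and
$$V_y=n^2\theta^3\sum_j\varphi(r,y-j)\,(Zg_j)(y-j).$$
This is antisymmetric by property 2 of Proposition 4. Young's inequality gives
$$\sum_yV_y^2\le Cn\sum_y\varphi^2Z^2,\qquad\sum_y|V_y|\le C\sqrt n\sum_y|\varphi|Z.$$
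Since $N\gg n^{3/2}$, (11) gives $\sqrt n\,e^{-N/64}\|Z_r(y)\|_{32}\le n^{-1}\bar Z_r(y)$. The claimed bound follows.

At an exchange of $u$ and $u+z$, the martingale jumps by
$$j_{u,z}=\theta(\eta_{u+z}-\eta_u)\sum_i\big(k_z(i)+O(\theta)\mathbf 1_{0\le i<z}\big)(\varphi Z)(u+i), \tag{12}$$
where $k_z(i)=\mathbf 1_{0\le i<z}+\ell_{-i}-\ell_{z-i}$. We have $\sum_ik_z(i)=z$, $\sum_i|k_z(i)|\le Cz$ and $|k_z(i)|\le C$. Hence
$$n^2\sum_uj_{u,z}^2\le Cz^2n\sum_y\varphi^2Z^2,\qquad|j_{u,z}|\le\frac C{\sqrt n}\sum_y|\varphi|Z. \tag{13}$$
Now use the Burkholder–Rosenthal inequality
$$\mathbb E|M_t|^{16}\le C\,\mathbb E\langle M\rangle_t^8+C\,\mathbb E\sum_{r\le t}|M_r-M_{r-}|^{16}.$$
The first bound in (13) and $D<\infty$ control the first term. In the second term, pass to the compensator, estimate fourteen factors by the second bound in (13) and two by the first, and apply Hölder's inequality. Both terms are at most $C[\![\varphi]\!]^{16}$. ∎

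### 4.2 Heat kernel bounds

Let $P_t(z)$ be the law of the displacement of the walk generated by $n^2\mathcal A$. Put
$$\omega_t=1+n\sqrt t,\qquad E_t^B(z)=\omega_t^{-1}\exp\big(-B|z+\beta n^2t|/\omega_t\big).$$
For every $B>0$,
$$|\nabla^kP_t(z)|\le C_B\,\omega_t^{-k}E_t^B(z)\qquad(0\le k\le3). \tag{14}$$
To see this, let $\Psi(\sigma)=d_+(e^\sigma-1)+d_-(e^{-\sigma}-1)$. For any real $b$,
$$P_t(z)=\frac1{2\pi}\int_{-\pi}^\pi e^{-\sigma z+n^2t\Psi(\sigma)}\,d\vartheta,\qquad\sigma=b+i\vartheta .$$
For $|b|\le B$ we have $\operatorname{Re}(\Psi(\sigma)+\beta\sigma)\le Cb^2-\vartheta^2/C$. Each gradient contributes a factor $O(|b|+|\vartheta|)$. Taking $b=\pm B/\omega_t$ proves (14).

Taking $b=0$ gives the local limit theorem
$$nP_t(z)-\mathcal P_t\big((z+\beta n^2t)/n\big)\to0,$$
uniformly in $z$ and $t\in[\delta,T]$, for each $\delta>0$. Here $\mathcal P_t$ is the kernel of $e^{tD\partial_X^2}$.

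Fix $B=4A(1+\sqrt T)$ and define
$$\Phi_t(x)=\sum_yE_t^B(y-x)\bar Z_0(y).$$
Since $B/(2\omega_t)\ge2A/n$, the definition of $\bar Z_0$ and (10) give
$$C^{-1}e^{A|[x]_t|}\le\Phi_t(x)\le Ct^{-1/2}e^{2A|[x]_t|},\qquad\frac1n\sum_xe^{-2A|[x]_t|}\Phi_t(x)\le C. \tag{15}$$
In case (b) of Theorem 1, $\Phi_t(x)$ is bounded for all $t\in[0,T]$ when $[x]_t$ is bounded. Indeed, $\bar Z_0$ is then bounded on $|y|\le Cn$, and $E^B_t(z)\le Cn^{-1}e^{-2A|z+\beta n^2t|/n}$ whenever $|z+\beta n^2t|\ge n$.

For $0\le r\le t\le T$ we claim that
$$\begin{aligned}\sum_yE^{2B}_{t-r}(y-x)\Phi_r(y)&\le C\,\Phi_t(x),\\ \sup_yE^{2B}_{t-r}(y-x)\Phi_r(y)&\le\big(\omega_{t-r}^{-1}+\omega_r^{-1}\big)\Phi_t(x).\end{aligned} \tag{16}$$
Put $a=|y-x+\beta n^2(t-r)|$ and $a'=|y'-y+\beta n^2r|$. The triangle inequality gives
$$\frac{E^{2B}_{t-r}(y-x)E_r^B(y'-y)}{E_t^B(y'-x)}\le\frac{\omega_t}{\omega_{t-r}\omega_r}\exp\Big(-\frac{Ba}{\omega_{t-r}}-Ba'\Big(\frac1{\omega_r}-\frac1{\omega_t}\Big)\Big).$$
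The second line of (16) follows from $\omega_t\le\omega_r+\omega_{t-r}$. For the first line, sum over $y$. If $\omega_r\ge\omega_t/2$, use the decay in $a$. Otherwise $\omega_{t-r}\ge\omega_t/2$, and we use the decay in $a'$.

### 4.3 Moments and regularity

Duhamel's formula reads
$$Y_t(x)=\sum_yP_t(y-x)Y_0(y)+U_t(x),$$
where $U_t(x)=\mathcal I_{0,t}(\varphi_{t,x})$ and $\varphi_{t,x}(r,y)=P_{t-r}(y-x)$.

**Lemma 9.** *For $0\le t'\le t\le T$ and $x,x'\in\mathbb Z$,*
$$\bar Z_t(x)\le C\Phi_t(x), \tag{17}$$
$$\|U_t(x)-U_{t'}(x')\|_{16}\le C\Big(|[x]_t-[x']_{t'}|+\sqrt{t-t'}+\frac1n\Big)^{1/4}\big(\Phi_t(x)+\Phi_{t'}(x')\big). \tag{18}$$

*Proof.* Let $\Gamma(t)=\sup_{r\le t,\,y}\bar Z_r(y)/\Phi_r(y)$. This is finite for each $n$, by (11) and (15). Note that $n/\omega_t\le t^{-1/2}$ and $n^{3/2}/\omega_t^2\le t^{-3/4}$. So (14) and (16) give, on any interval $[t_0,t]$,
$$\frac{[\![\varphi_{t,x}]\!]}{C\Phi_t(x)}\le\int_{t_0}^t\frac{\Gamma(r)\,dr}{(t-r)^{3/4}}+\Big(\int_{t_0}^t\Big[\frac1{\sqrt{t-r}}+\frac1{\sqrt r}\Big]\Gamma(r)^2dr\Big)^{1/2}+\frac{\Gamma(t)}{\sqrt n}. \tag{19}$$
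Duhamel's formula, Lemma 8 and Hölder's inequality now give
$$\Gamma(t)\le C+C\Big(\int_0^t\Gamma(r)^5dr\Big)^{1/5}+Cn^{-1/2}\Gamma(t).$$
Absorb the last term and apply Gronwall's lemma to $\Gamma^5$. This proves (17).

Let $h=|x-x'|/n$. By (14), for $k\le2$,
$$|\nabla^k(\varphi_{t,x}-\varphi_{t,x'})(r,y)|\le C\min\Big(1,\frac{nh}{\omega_{t-r}}\Big)\,\omega_{t-r}^{-k}\big(E^{2B}_{t-r}(y-x)+E^{2B}_{t-r}(y-x')\big).$$
The minimum is at most $h^{1/4}(t-r)^{-1/8}$, and the integrals in (19) remain finite with this extra singularity. Also $n^{-1/2}\le h^{1/4}$ if $x\ne x'$. Therefore
$$\|U_t(x)-U_t(x')\|_{16}\le Ch^{1/4}\big(\Phi_t(x)+\Phi_t(x')\big).$$

For different times, write
$$U_t(x)-U_{t'}(x')=\sum_yP_{t-t'}(y-x)\big(U_{t'}(y)-U_{t'}(x')\big)+\mathcal I_{t',t}(\varphi_{t,x}).$$
By (19), the last term has norm at most $C((t-t')^{1/4}+n^{-1/2})\Phi_t(x)$. In the sum, use the spatial estimate together with
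$$|y-x'|/n\le|[x]_t-[x']_{t'}|+|y-x+\beta n^2(t-t')|/n.$$
Applying (14) with $3B$ in place of $B$, and then (16), proves (18). ∎

Combining (14), (18) and $Y=Z(1+O(\theta))$, we obtain
$$\|Z_t(x)-Z_t(x')\|_{16}\to0 \tag{20}$$
uniformly for $t\in[\delta,T]$, bounded $[x]_t$, and $|x-x'|\le\sqrt n$.

**Tightness.** Fix a compact rectangle in $(0,T]\times\mathbb R$, or in $[0,T]\times\mathbb R$ in case (b). The function $\Phi$ is bounded there, in the coordinates $(t,[x]_t)$.

The first term of Duhamel's formula converges to $\mathcal P_t*\zeta$, uniformly on the rectangle and in probability. Indeed, (10) and (14) control the tails, and the local limit theorem and vague convergence handle the rest. Near $t=0$ in case (b), use (14) and the continuity of the limiting initial profile.

On the grid $n^{-2}\mathbb Z\times n^{-1}\mathbb Z$, (18) bounds the sixteenth moments of the increments of $U$ by the fourth power of the parabolic distance. The parabolic dimension is $3$, so Kolmogorov's criterion gives tightness of the interpolated grid values.

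Finally, the number of jumps across a bond in time $n^{-2}$ is dominated by a Poisson variable of bounded mean. By a union bound, with probability tending to one, $\log\mathcal Z^n$ oscillates by $O(n^{-1/2}\log n)$ on every grid cell. Hence $\mathcal Z^n$ is tight for locally uniform convergence, and its limit points are continuous.

## 5. Identification of the limit

**Lemma 10.** *Let $f=f_n$ be bounded in $\mathcal B$, with $f_\emptyset\to0$. For $k\in\{1,2\}$, $\psi\in C_c(\mathbb R)$ and $0<\delta<t\le T$,*
$$\int_\delta^t\frac1n\sum_x\psi([x]_r)\,Z_r(x)^k\,\tau^xf\,dr\to0\quad\text{in }L^1.$$

*Proof.* By (17), the monomials not supported in $[-b,b]$ contribute $O(1/b)$. So it suffices to treat $f=\xi_\Lambda$ for a fixed $\Lambda\ne\emptyset$. Suppose $a=\max\Lambda\ge1$. Otherwise $\min\Lambda\le0$, and the mirror-image argument applies.

Put $\Lambda'=\Lambda\setminus\{a\}$ and $l=\lfloor\sqrt n\rfloor$. Then
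$$\xi_\Lambda=\xi_{\Lambda'}\,\frac1l\sum_{i=0}^{l-1}\xi_{a+i}+\sum_{i=0}^{l-2}\Big(1-\frac{i+1}l\Big)\xi_{\Lambda'}(\xi_{a+i}-\xi_{a+i+1}).$$
Each term of the second sum is odd under an exchange that fixes $H(0)$. Lemma 7 applies to its contribution $I$, with
$$\Sigma^2\le C\frac{l^2}{n^2}\int_\delta^t\sum_x\psi([x]_r)^2Z_r(x)^{2k}\,dr.$$
The second sum is bounded by $2$ in absolute value, so (17) bounds both $\|I\|_2$ and $\|\Sigma\|_2$. Hence $\|I\|_1=O(n^{-1/8})$.

For the first sum, $|\theta|l$ is bounded above and below. Therefore
$$Z(x)\Big|\frac1l\sum_{i=0}^{l-1}\xi_{x+a+i}\Big|\le C|Z(x+l)-Z(x)|+\frac ClZ(x).$$
Its contribution vanishes by (17) and (20). ∎

Let $\mathcal Z$ be a limit point. Fix $\psi\in C_c^\infty(\mathbb R)$ and put $\varphi(r,y)=n^{-1}\psi([y]_r)$. By Taylor's formula,
$$(\partial_r+n^2\mathcal A^*)\varphi=n^{-1}\big(D\psi''([y]_r)+O(n^{-1})\big),$$
with the error supported on a bounded set of values of $[y]_r$. Using (15) and (17), we get for $0\le t_0\le t$
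$$\langle\mathcal Z_t^n,\psi\rangle-\langle\mathcal Z_{t_0}^n,\psi\rangle-D\int_{t_0}^t\langle\mathcal Z_r^n,\psi''\rangle\,dr=\mathcal I_{t_0,t}(\varphi)+o(1)\quad\text{in }L^{16}. \tag{21}$$

**The initial condition.** On $[0,\delta]$, (15) and (17) give $[\![\varphi]\!]\le C(\delta^{1/4}+n^{-1/2})$. Hence
$$\|\langle\mathcal Z_\delta,\psi\rangle-\langle\zeta,\psi\rangle\|_{16}\le C\delta^{1/4}. \tag{22}$$

**The drift.** On $[\delta,t]$, all four drift terms of $\mathcal I_{\delta,t}(\varphi)$ vanish in $L^1$. The $F$ term is $O(n^{-1/2})$ after two summations by parts. The $g_j$ term is $O(n^{-1/8})$ by Lemma 8. Lemma 10 and property 1 of Proposition 4 handle the $W$ term and, after one summation by parts, the $G$ term.

**The quadratic variation.** Let $M^n$ be the martingale part of $\mathcal I_{\delta,t}(\varphi)$. Then
$$\langle M^n\rangle_t=n^2\int_\delta^t\sum_{z>0}\sum_uc_{u,u+z}\,j_{u,z}^2\,dr.$$
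By (13), the terms with $z>b$ contribute at most $C\sum_{z>b}z^2s(z)$ in $L^1$.

Fix $z$ and put $f(u)=\psi([u]_r)Z_r(u)$. The quantity $\frac1n\mathbb E\sum_u(f(u+i)-f(u))^2$ is bounded uniformly in $i$. By (20), it tends to zero uniformly for $|i|\le\sqrt n$. Also $\sum_{|i|>\sqrt n}|k_z(i)|\to0$. In (12) we may therefore replace $\sum_ik_z(i)f(u+i)$ by $zf(u)$. Since $c_{u,u+z}=s(z)(1+O(\theta))$, this gives, in $L^1$,
$$\langle M^n\rangle_t=n\theta^2\sum_{z>0}z^2s(z)\int_\delta^t\frac1n\sum_u\psi([u]_r)^2Z_r(u)^2e_{u,u+z}\,dr+o(1).$$
Lemma 10 replaces $e_{u,u+z}$ by $2\chi$. As $2\chi Dn\theta^2\to\kappa^2$,
$$\langle M^n\rangle_t=\kappa^2\int_\delta^t\langle(\mathcal Z^n_r)^2,\psi^2\rangle\,dr+o(1).$$

**Conclusion.** The variables $M^n_t$ are bounded in $L^{16}$, and $\langle M^n\rangle_t$ is bounded in $L^8$. So the martingale identities pass to the limit. Letting $\delta\downarrow0$ and using (22), we find that
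$$M_t(\psi)=\langle\mathcal Z_t,\psi\rangle-\langle\zeta,\psi\rangle-D\int_0^t\langle\mathcal Z_r,\psi''\rangle\,dr$$
is a continuous martingale in the filtration of $\mathcal Z$, with bracket $\kappa^2\int_0^t\langle\mathcal Z_r^2,\psi^2\rangle\,dr$. The integrals converge at zero because (15), (17) and Fatou's lemma give
$$\|\mathcal Z_t(X)\|_2\le Ct^{-1/2}e^{2A|X|},\qquad\int e^{-2A|X|}\|\mathcal Z_t(X)\|_2\,dX\le C. \tag{23}$$

By the martingale representation theorem ([KS]; see also [BG]), there is a space-time white noise on an extension of the probability space such that $M_t(\psi)=\kappa\int_0^t\!\int\psi\,\mathcal Z\,d\mathcal W$. The bounds (23) allow us to test against $\mathcal P_{t+\varepsilon-r}(X-\cdot)$ and let $\varepsilon\downarrow0$. This yields the mild equation
$$\mathcal Z_t(X)=\mathcal P_t*\zeta(X)+\kappa\int_0^t\!\!\int\mathcal P_{t-r}(X-X')\,\mathcal Z_r(X')\,\mathcal W(dr\,dX').$$

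Iterate this equation, and let $\epsilon_k(t)$ be the second moment of the $k$th remainder, integrated against $e^{-4A|X|}dX$. By (23), $\epsilon_0(t)\le Ct^{-1/2}$. By the Itô isometry,
$$\epsilon_{k+1}(t)\le C\int_0^t(t-r)^{-1/2}\epsilon_k(r)\,dr.$$
Hence $\epsilon_k(t)\to0$, and $\mathcal Z$ equals the Wiener chaos series of the solution of (2). All limit points therefore have the same law. This proves Theorem 1. ∎

## 6. Finite variance is not enough

*Proof of Proposition 3.* Let $a_n(\pm1)=\pm\frac12$ and $a_n=0$ elsewhere, so that $m_n=1$. For integers $1<z_1<z_2<\cdots$ to be chosen, put
$$s(\pm1)=1,\qquad s(\pm z_k)=2^{-k}z_k^{-2},$$
and $s=0$ elsewhere. Then $D=2$. Let $s_k$ be the restriction of $s$ to $[-z_k,z_k]$. Its diffusion constant is $D_k=2-2^{-k}$.

Start from step data and put $\Xi_n=n^{-1/2}\big(\frac14n^{3/2}-\mathcal N_1(0)\big)$. At $\rho=\frac12$, $t=1$ and $X=0$, the expression (5) equals
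$$\Xi_n/D+\tfrac12\log n+O(1).$$
Corollary 2(b) applies to the finite-range rates $s_k$. It shows that $\Xi_n/\log n\to-D_k/2$ in probability under these rates. Since $D_k<2$, once $z_1,\dots,z_k$ are chosen we can find $n_k\ge k$ with
$$\mathbb P^{s_k}\big(\tfrac12\Xi_{n_k}+\tfrac12\log n_k>k\big)>1-1/k. \tag{24}$$

Fix $n=n_k$. There is a finite integer $b$ such that, with probability at least $1-1/k$, the $s_k$-process agrees with the step configuration outside $[-b,b]$ up to time $1$. While this holds, at most $z+2b+1$ pairs at distance $z$ have different occupation variables. The total rate of the additional jumps of the $s$-process is then at most
$$n_k^2\sum_{j>k}2^{-j}z_j^{-2}(z_j+2b+1)\le\frac{n_k^2(2b+2)}{z_{k+1}}.$$
Choose $z_{k+1}>z_k$ so that this is less than $1/k$.

Whatever the later choices, the two processes can then be coupled to agree up to time $1$ with probability at least $1-2/k$. So (24) holds for the $s$-process with $1-3/k$ in place of $1-1/k$. Along $n_k$, the expression (5) tends to $+\infty$ in probability. ∎
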